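\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Global regularity and shock formation for ideal compressible MHD equations with heat conduction as the only dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It has been an open problem whether heat conduction by itself can keep small solutions of the multi-dimensional compressible magnetohydrodynamic (MHD) equations smooth for all time. The known global results near a background magnetic field rely on viscosity, resistivity or a damping force. In this paper we remove all three. On $\T^2$ we show that the answer is decided by the arithmetic of the background field $b$. If $b$ is Diophantine with exponent $r$, then small perturbations in $H^m$, $m>2r+4$, are global and decay algebraically. If it is not, and the Alfv\'en speed is nonzero and differs from the isothermal sound speed, then there are smooth perturbations, arbitrarily small in $H^{r+2}$, whose gradient blows up in finite time. On $\T^3$ we obtain global existence and decay in a rotating frame, for almost every background field and rotation vector. The global results use the way in which Jiu, Liu and Xie turn a dissipation with loss of derivatives into decay.
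\end{abstract}

\section{Introduction}
\subsection{Background and Motivation}

This paper deals with a heat-conducting polytropic gas that has neither viscosity nor resistivity. On $\T^d=(\R/2\pi\Z)^d$, $d=2,3$, its equations are
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u+\Omega\times u)+\nabla(\rho\theta)=B\cdot\nabla B-\tfrac12\nabla|B|^2,\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+\rho\theta\dv u=\kappa\Delta\theta,\\
&B_t+u\cdot\nabla B-B\cdot\nabla u+B\dv u=0,\qquad \dv B=0.
\end{aligned}\right.
\end{equation}
Here $\rho$ is the density, $\theta$ the temperature, $u\in\R^d$ the velocity and $B\in\R^d$ the magnetic field. The specific heat $c_v$ and the conductivity $\kappa$ are arbitrary positive constants. For $d=3$ the constant vector $\Omega$ describes a rotating frame. \emph{For $d=2$ the term $\Omega\times u$ is absent.} The model is natural when thermal diffusion far exceeds the viscous and magnetic ones, as in the radiative interior of a star.

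We study the perturbation
\[
U=(a,u,\vt,H)=(\rho-1,\,u,\,\theta-1,\,B-b)
\]
of the equilibrium with a constant field $b$. Let $\av{\cdot}$ denote the spatial mean. We call the data $U_0$ \emph{admissible} if $\dv B_0=0$ and, at $t=0$,
\begin{equation}\label{means}
\av{\rho}=1,\quad \av{\rho u}=0,\quad \av{B}=b,\quad
\av{c_v\rho\theta+\tfrac12\rho|u|^2+\tfrac12|B|^2}=c_v+\tfrac12|b|^2 .
\end{equation}
These identities persist in time. They say that the solution and the equilibrium have the same conserved quantities. In our units the Alfv\'en speed is $|b|$ and the isothermal sound speed is $1$.

When $\kappa=0$ the system is hyperbolic, and small waves form shocks \cite{John,ACY}. In one-dimensional thermoelasticity, heat conduction prevents this for small data \cite{Sl}, though not for data with a large gradient \cite{DH,HM}. For one-dimensional MHD see \cite{KO}. The general theory of partially dissipative systems \cite{Ka,SK} requires the Shizuta--Kawashima condition, that every linear plane wave be damped. For $d\ge2$, system \eqref{mhd} violates this condition, whatever $b$ is.

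On the torus only integer wave vectors occur, and they may avoid the undamped directions.

\smallskip
\noindent{\bf Diophantine condition}: a vector $b\in\R^d$ satisfies $(D_r)$ if
\begin{equation}\label{dio}
\inf_{k\in\Z^d\setminus\{0\}}|k|^r|b\cdot k|>0 .
\end{equation}
We call $b$ Diophantine if this holds for some $r$. For each $r>d-1$ it holds for almost every $b$.
\smallskip

Chen, Zhang and Zhou \cite{CZZ} brought this condition into the study of incompressible MHD. Wu and Zhai \cite{WZ} used it for viscous, non-resistive, isentropic compressible flow. Jiu, Liu and Xie then lowered the required regularity as follows.

\smallskip
\noindent{\bf Theorem [Jiu--Liu--Xie, \cite{JLX}].} {\it Let $d\ge2$, let $b$ satisfy $(D_r)$ with $r>d-1$, and let $m>3r+3$. For the viscous, non-resistive, isentropic MHD system on $\T^d$, small $H^m$ perturbations that preserve mass, momentum and mean magnetic field are global. Their $H^\alpha$ norm is $O\big((1+t)^{-\frac{m-\alpha}{2(r+1)}}\big)$ for $r+1\le\alpha\le m$.}
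\smallskip

Later work has steadily reduced the dissipation. Wu, Xu and Zhai \cite{WXZ} treated inviscid flow with resistivity and heat conduction, and Li and Qiao \cite{LQ} treated inviscid, resistive, isentropic flow. Qiao, Sun, Wu and Xu \cite{QSWX} treated the full system with viscosity alone. The closest results to ours concern flow with neither viscosity nor resistivity. Qiao, Wu, Xu and Zhai \cite{QWXZ} obtained global isentropic solutions after adding a damping force to the momentum equation. An extension by Lin and Xu, with both damping and heat conduction, is reported in \cite{QSWX}. For viscous flow, the Diophantine condition can be dispensed with in several settings \cite{LLWX,QSWX2}.

In each of these works some dissipation acts directly on $u$ or on $B$. This leaves two questions. Is heat conduction enough on its own? If so, is the Diophantine condition only a convenience of the proof? To our knowledge neither has been answered. We answer both in two dimensions.

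\subsection{Main results}

\begin{theorem}\label{thm1}
Let $d=2$ and let $b$ satisfy $(D_r)$ with $r\ge1$. Let $m>2r+4$ be an integer and fix $s\in(2,m-2r-2)$. There are $\e_0,C>0$ such that, for all admissible data with $\|U_0\|_{H^m}\le\e_0$, system \eqref{mhd} has a unique global solution $U\in C([0,\infty);H^m)$. For $t\ge0$ and $s\le\alpha\le m$,
\begin{equation}\label{decay}
\|U(t)\|_{H^\alpha}\le C\|U_0\|_{H^m}(1+t)^{-\frac{m-\alpha}{2(r+1)}} .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $d=2$, $|b|\notin\{0,1\}$ and $r\ge0$. Suppose that $b$ does \emph{not} satisfy $(D_r)$. For every $\delta>0$ there are admissible data $U_0\in C^\infty(\T^2)$ with $\|U_0\|_{H^{r+2}}\le\delta$ whose smooth solution has a finite lifespan $T_*$. Moreover,
\[
\sup_{[0,T_*)\times\T^2}\big(|U|+|\nabla\theta|+|\theta_t|\big)\le\delta,\qquad
\limsup_{t\to T_*}\|\nabla(\rho,u,B)(t)\|_{L^\infty}=\infty .
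\]
\end{theorem}

Together, the two theorems give a characterization.

\begin{corollary}\label{cor}
Let $d=2$ and $|b|\notin\{0,1\}$. All admissible data in some $C^\infty$ neighborhood of zero generate global smooth solutions if and only if $b$ is Diophantine.
\end{corollary}

\begin{theorem}\label{thm3}
Let $d=3$ and suppose that $b$, $\Omega$ and $b\times\Omega$ satisfy $(D_r)$. There is $\gamma\ge1$, depending only on $r$, with the following property. For every integer $m>2\gamma+\frac52$ and every $s\in(\frac52,m-2\gamma)$, the conclusion of Theorem \ref{thm1} holds with $r+1$ replaced by $\gamma$ in \eqref{decay}.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} applies to almost every $b$ with $m=7$. On the other hand, the non-Diophantine vectors form a residual set that contains all rational directions. So both alternatives in Corollary \ref{cor} occur on dense sets of fields. In particular, the field $b=(2,0)$ admits blow-up from data that are arbitrarily small in $C^\infty$.
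\end{remark}

\begin{remark}
The rate in \eqref{decay} is the one found in \cite{JLX} for viscous flow, although here only one of the six unknowns is diffused.
\end{remark}

\begin{remark}
For $r>2$ the hypothesis of Theorem \ref{thm3} holds for almost every $(b,\Omega)$, since the cross product is a submersion wherever it is nonzero. Without rotation, decay fails in three dimensions. Indeed, let $\tilde B$ be divergence-free with mean $b$ and constant modulus. Then $B=\tilde B(x-tb)$, $u=b-B$, with constant $\rho$ and $\theta$, is an exact Alfv\'en wave.
\end{remark}

\begin{remark}
Three questions are not settled here: the exact Sobolev threshold between $r+2$ and $2r+4$, blow-up for $|b|=1$, and global existence for $d=3$ with $\Omega=0$.
\end{remark}

\subsection{Challenges and methodology}

{\bf Dissipation mechanism}: Let $b_1$ and $b_2$ be the components of $b$ along and across a wave vector $k\in\Z^2$. Heat conduction damps the temperature. The damping passes in turn to the longitudinal velocity, the total pressure, the transverse velocity and the magnetic field. The last two links carry the factor $b_1b_2$, so the chain breaks both for $k\perp b$ and for $k\parallel b$. Since $\Z^2$ is invariant under a quarter turn, one Diophantine condition controls both degeneracies. We encode the chain in a compensating functional in the sense of \cite{Ka,SK}, with graded weights as in Beauchard and Zuazua \cite{BZ}.

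{\bf Decay with loss of derivatives}: The dissipation so obtained is $r+1$ derivatives weaker than the energy. At this point we use the key idea of \cite{JLX}. Interpolation with the small top norm lets the weak dissipation absorb the nonlinear terms. A time-dependent frequency splitting, in the spirit of Schonbek \cite{Sch}, then converts the top norm into algebraic decay.

{\bf Shock formation}: A nearly transverse wave travelling at a small angle $\e$ to the field is damped at a rate of order $\e^2$. It steepens at a rate of order $\e$ times its gradient; this is the cubic effect of Cohen and Kulsrud \cite{CK}. A gradient $M\e$ with $M$ large should therefore blow up, however small $\e$ is. To prove it we use John's wave decomposition \cite{John} and follow the Jacobian of the characteristics as in \cite{CP,ACY}.

There are two further difficulties. First, the wave circles the torus at least of order $(M\e^2)^{-1}$ times before it breaks, so the wave families never separate. We use the heat conduction itself to keep the sound waves of size $\e^2$. Second, we need $\theta_t$ to stay bounded while the velocity gradient is controlled only in $L^1$, which is a failing endpoint of parabolic regularity. A corrected unknown, given in \eqref{Qdef}, removes the singular source.

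\subsection{Organization of the paper}

Section 2 collects the tools. Section 3 contains the energy estimates and the dissipation mechanism. Theorems \ref{thm1} and \ref{thm3} are proved in Section 4, and Theorem \ref{thm2} in Section 5.

\section{Preliminaries}

We write $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^s}=\|\Lambda^sf\|_{L^2}$. Both inequalities of the first lemma are used in the manner of \cite{JLX}.

\begin{lemma}\label{lem:split}
If $\gamma>0$, $m\ge s+2\gamma$ and $K\ge1$, then
\begin{align}
\|f\|_{H^s}^3&\le\|f\|_{H^{s-\gamma}}^2\|f\|_{H^m},\label{interp}\\
K^{-1}\|f\|_{H^s}^2&\le\|f\|_{H^{s-\gamma}}^2+K^{-1-\frac{m-s}{\gamma}}\|f\|_{H^m}^2.\label{split}
\end{align}
\end{lemma}
\begin{proof}
The first is H\"older's inequality for the Fourier coefficients, since $3s=2(s-\gamma)+(s+2\gamma)$. For the second, separate the modes with $(1+|k|^2)^\gamma\le K$ from the others.
\end{proof}

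\begin{lemma}[\cite{KP,Tay}]\label{lem:KP}
For $\alpha\ge1$,
\[
\|[\Lambda^\alpha,f]g\|_{L^2}\le C\big(\|\nabla f\|_{L^\infty}\|g\|_{H^{\alpha-1}}+\|f\|_{H^\alpha}\|g\|_{L^\infty}\big).
\]
If $\Phi$ is smooth and $\Phi(0)=0$, then $\|\Phi(f)\|_{H^\alpha}\le C(\|f\|_{L^\infty})\|f\|_{H^\alpha}$.
\end{lemma}

System \eqref{mhd} is symmetric hyperbolic in $(\rho,u,B)$ and parabolic in $\theta$, so the classical local theory applies.

\begin{lemma}[\cite{VH,Ka}]\label{lem:local}
Let $m\ge4$ be an integer, $U_0\in H^m$, $|U_0|<\frac14$ and $\dv B_0=0$. There is a unique maximal solution $U\in C([0,T_*);H^m)$, with $\nabla\vt\in L^2_{\rm loc}([0,T_*);H^m)$. If $|U|\le\frac14$ and $\|U\|_{H^m}$ is bounded on $[0,T_*)$, then $T_*=\infty$.
\end{lemma}

The last lemma is needed only in Section 5. There we meet functions of period $\ell\le2\pi$. We regard them as functions on a circle whose length is a multiple of $\ell$ lying in $[2\pi,4\pi]$. This makes all embedding constants independent of $\ell$.

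\begin{lemma}\label{lem:nash}
Let $Q_t-(DQ_y)_y=F$, where all functions are smooth and $\ell$-periodic in $y$, and $0<D_0\le D\le D_1$. There are $\nu\in(0,1)$ and $C$, depending only on $D_0$ and $D_1$, such that
\[
|Q(t,y)-Q(t,y')|\le2\|Q(0)\|_{L^\infty}+C|y-y'|^\nu\sup_{t'\le t}\av{|F(t')|}.
\]
\end{lemma}
\begin{proof}
The maximum principle handles the initial data. By Nash's estimates \cite{Nash}, the solution operator from time $t'$ to time $t$ maps $L^1$ to $C^\nu$ with norm at most $C(t-t')^{-(1+\nu)/2}$ when $t-t'\le2$. It fixes constants. On functions of mean zero it decays exponentially in $L^2$, by the energy identity and Poincar\'e's inequality. Hence, for all $t>t'$, the H\"older seminorm of the image of $f$ is at most $C(t-t')^{-(1+\nu)/2}e^{-c(t-t')}\av{|f|}$. This bound is integrable in $t'$, and Duhamel's formula gives the claim.
\end{proof}

\section{A priori estimates}

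In this section $U$ is a solution with admissible data and $|U|\le\frac14$.

\subsection{The mean values}

By \eqref{means} we have $\av a=0$, $\av H=0$, $\av u=-\av{au}$ and
$c_v\av\vt=-\av{c_va\vt+\frac12\rho|u|^2+\frac12|H|^2}$. Therefore
\begin{equation}\label{zero}
|\av U|\le C\|U\|_{L^2}^2 .
\end{equation}

\subsection{Energy estimates}

The perturbation satisfies
\begin{equation}\label{pert}
\left\{\begin{aligned}
&a_t+u\cdot\nabla a+\rho\dv u=0,\\
&u_t+u\cdot\nabla u+\tfrac\theta\rho\nabla a+\nabla\vt+\tfrac1\rho\Big(\sum_iB_i\nabla H_i-B\cdot\nabla H\Big)=-\Omega\times u,\\
&\vt_t+u\cdot\nabla\vt+\tfrac{\theta}{c_v}\dv u=\tfrac{\kappa}{c_v\rho}\Delta\vt,\\
&H_t+u\cdot\nabla H+B\dv u-B\cdot\nabla u=0 .
\end{aligned}\right.
\end{equation}
Write the left side as $U_t+\sum_jA_j(U)\partial_jU$. With $A_0=\operatorname{diag}(\theta/\rho,\ \rho I,\ c_v\rho/\theta,\ I)$, every matrix $A_0A_j$ is symmetric. The energy
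\[
\mathcal E_\alpha=\int A_0(U)\Lambda^\alpha U\cdot\Lambda^\alpha U\,dx
\]
is comparable to $\|U\|_{H^\alpha}^2$.

\begin{lemma}\label{lem:energy}
For $1\le\alpha\le m$,
\begin{equation}\label{energy}
\frac{d}{dt}\mathcal E_\alpha+\kappa\|\nabla\vt\|_{H^\alpha}^2\le C\big(\|\nabla U\|_{L^\infty}+\|\nabla U\|_{L^\infty}^2+\|\Delta\vt\|_{L^\infty}\big)\|U\|_{H^\alpha}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Apply $\Lambda^\alpha$ to \eqref{pert} and pair with $2A_0\Lambda^\alpha U$. At top order this is justified by the usual mollification. The Coriolis term vanishes pointwise, and we get
\begin{align*}
\frac{d}{dt}\mathcal E_\alpha={}&\int\Big(\partial_tA_0+\sum_j\partial_j(A_0A_j)\Big)\Lambda^\alpha U\cdot\Lambda^\alpha U
-2\sum_j\int A_0[\Lambda^\alpha,A_j]\partial_jU\cdot\Lambda^\alpha U\\
&+2\kappa\int\theta^{-1}(\Delta\Lambda^\alpha\vt)\Lambda^\alpha\vt
+2\kappa\int\frac\rho\theta\big([\Lambda^\alpha,\rho^{-1}]\Delta\vt\big)\Lambda^\alpha\vt .
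\end{align*}
We have $|\partial_tA_0|\le C(|\nabla U|+|\Delta\vt|)$. With Lemma \ref{lem:KP}, applied to $A_j(U)-A_j(0)$, this bounds the first line by the right side of \eqref{energy}. After an integration by parts and another use of Lemma \ref{lem:KP}, the second line is at most
\[
-\tfrac85\kappa\|\nabla\vt\|_{H^\alpha}^2+C\|\nabla U\|_{L^\infty}\|\nabla\vt\|_{H^\alpha}\|U\|_{H^\alpha}+C\|\Delta\vt\|_{L^\infty}\|U\|_{H^\alpha}^2 .
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{The dissipation mechanism in two dimensions}

For $k\ne0$ put $N=|k|$ and $n=k/N$. The linearization of \eqref{pert} at frequency $k$ is the system $\dot W=\mathcal L_kW$ given by
\begin{equation}\label{lin}
\begin{aligned}
\dot a&=-ik\cdot u, &\dot u&=-ik(a+\vt+b\cdot H)+i(b\cdot k)H-\Omega\times u,\\
c_v\dot\vt&=-ik\cdot u-\kappa N^2\vt,\quad &\dot H&=i(b\cdot k)u-i(k\cdot u)b .
\end{aligned}
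\end{equation}
It acts on the space $\mathcal V_k$ of complex vectors $W=(a,u,\vt,H)$ with $k\cdot H=0$. With the norm $|W|^2=|a|^2+|u|^2+c_v|\vt|^2+|H|^2$,
\begin{equation}\label{lindiss}
\operatorname{Re}(\mathcal L_kW,W)=-\kappa N^2|\vt|^2 .
\end{equation}

\begin{lemma}\label{lem:2d}
Let $d=2$, let $b$ satisfy $(D_r)$ and put $\gamma=r+1$. There are Hermitian forms $\mathcal I_k$ on $\mathcal V_k$ such that, along \eqref{lin} and uniformly in $k\neq0$,
\begin{equation}\label{comp}
|\mathcal I_k(W)|\le CN^{-1}|W|^2,\qquad
\frac d{dt}\mathcal I_k(W)\le-cN^{-2\gamma}|W|^2+CN^2|\vt|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Write $b=b_1n+b_2n^\perp$, $u=vn+wn^\perp$, $H=hn^\perp$ and $P=a+b_2h$. Then
\begin{gather*}
c_v\dot\vt=-iNv-\kappa N^2\vt,\qquad \dot v=-iN(P+\vt),\qquad
\dot P=-iN\big((1+b_2^2)v-b_1b_2w\big),\\
\dot w=iNb_1h,\qquad \dot h=iN(b_1w-b_2v).
\end{gather*}
Put $(X_0,\dots,X_4)=(N|\vt|,\ |v|,\ |P|,\ |b_1b_2w|,\ |b_1b_2h|)$ and
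\[
I_1=\frac{c_v}N\im(\vt\bar v),\quad I_2=\frac1N\im(v\bar P),\quad
I_3=-\frac{b_1b_2}N\im(P\bar w),\quad I_4=-\frac{b_1b_2^2}N\im(w\bar h).
\]
Direct differentiation, with $N\ge1$, gives
\begin{align*}
\dot I_1&\le-X_1^2+CX_0(X_0+X_1+X_2),&
\dot I_2&\le-X_2^2+C(X_0X_2+X_1^2+X_1X_3),\\
\dot I_3&\le-X_3^2+C(X_1X_3+X_2X_4),&
\dot I_4&\le-X_4^2+C(X_3^2+X_1X_3).
\end{align*}
Let $(p_0,\dots,p_4)=(0,4,7,9,10)$. Every error $X_iX_l$ in $\dot I_j$ satisfies $2p_j\ge p_i+p_l+1$. For $0<\eta<1$ it follows that
\[
\eta^{p_j}X_iX_l\le\eta^{1/2}\big(\eta^{p_i}X_i^2+\eta^{p_l}X_l^2\big).
\]
Fix $\eta$ small and set $\mathcal I_k=\sum_{j=1}^4\eta^{p_j}I_j$. Then
\begin{equation}\label{chain}
\frac d{dt}\mathcal I_k\le-c\,(X_1^2+X_2^2+X_3^2+X_4^2)+CX_0^2 .
\end{equation}
Since $a=P-b_2h$, we have $|b_1b_2|^2|W|^2\le C\sum_{j=0}^4X_j^2$. Both $k$ and $k^\perp$ belong to $\Z^2$, so \eqref{dio} gives $\min(|b_1|,|b_2|)\ge cN^{-r-1}$. Also $\max(|b_1|,|b_2|)\ge|b|/\sqrt2$. Hence $|b_1b_2|\ge cN^{-r-1}$, and \eqref{comp} follows.
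\end{proof}

\begin{remark}\label{rem:acoustic}
Inequality \eqref{chain} holds for every $b$ and every real $N\ge1$. Take $b=0$ and combine it with \eqref{lindiss}. We find that the one-dimensional system
\[
a_t+v_y=0,\qquad v_t+(a+\vt)_y=0,\qquad c_v\vt_t+v_y=\kappa\vt_{yy}
\]
decays like $Ce^{-ct}$, uniformly over all frequencies of modulus at least $1$.
\end{remark}

\subsection{The dissipation mechanism in three dimensions}

\begin{lemma}\label{lem:3d}
Under the hypothesis of Theorem \ref{thm3}, there are Hermitian forms satisfying \eqref{comp} for some $\gamma=\gamma(r)\ge1$.
\end{lemma}
\begin{proof}
We first show that, for some $j=j(r)\geq0$,
\begin{equation}\label{res}
|(i\xi-\mathcal L_k)^{-1}|\le CN^j\qquad\text{on }\mathcal V_k,\text{ for all }\xi\in\R .
\end{equation}
Since $|\mathcal L_k|\le C_0N^2$, the resolvent is bounded by $2/|\xi|$ when $|\xi|\ge2C_0N^2$. So let $|\xi|\le2C_0N^2$, $|W|=1$ and $F=(i\xi-\mathcal L_k)W$. We may assume $|F|\le1$. Write $x\approx0$ if $|x|\le CN^{j'}|F|^{1/2}$ for some $j'=j'(r)$.

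By \eqref{lindiss}, $\vt\approx0$. The equations for $\vt$, $a$ and $H$ then give
\[
k\cdot u\approx0,\qquad \xi a\approx0,\qquad u-\sigma H\approx0,\qquad\text{where }\sigma=\frac{\xi}{b\cdot k}=O(N^{r+2}).
\]
The equation for $u$ becomes
\[
i(b\cdot k)(\sigma^2-1)H+\sigma\,\Omega\times H+ik(a+b\cdot H)\approx0 .
\]
Expand $H=H_+e_++H_-e_-$ in the orthonormal basis with $n\times e_\pm=\mp ie_\pm$. Using the bilinear dot product, $\Omega\times e_\pm=\mp i(\Omega\cdot n)e_\pm\pm i(\Omega\cdot e_\pm)n$. Hence
\begin{equation}\label{hel}
D_\pm H_\pm\approx0,\qquad Na+H_+\,g_+\cdot e_++H_-\,g_-\cdot e_-\approx0,
\end{equation}
where $D_\pm=(b\cdot k)(\sigma^2-1)\mp\sigma\,\Omega\cdot n$ and $g_\pm=Nb\pm\sigma\Omega$.

If $|\sigma|\le c_1N^{-r}$ with $c_1$ small, then $|D_\pm|\ge cN^{-r}$, so $H\approx0$. Otherwise $|\xi|\ge cN^{-2r}$, so $a\approx0$. In this case $|D_+-D_-|\ge cN^{-2r-1}$, so one of $H_+,H_-$ is $\approx0$. The real vectors $g_\pm$ are orthogonal to $b\times\Omega$, and $|g_\pm|\ge\operatorname{dist}(b,\R\Omega)>0$. Therefore
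\[
\sqrt2\,|g_\pm\cdot e_\pm|=|g_\pm\times n|\ge c\,|n\cdot(b\times\Omega)|\ge cN^{-r-1}.
\]
By \eqref{hel}, the other component is $\approx0$ as well.

In both cases $H\approx0$. Then $u\approx0$, and $a\approx0$ by \eqref{hel}. As $|W|=1$, this proves \eqref{res}.

By \eqref{lindiss} and \eqref{res}, the spectrum of $\mathcal L_k$ lies in the open left half-plane. Plancherel's theorem gives
\[
\mathcal G_k(W):=\int_0^\infty|e^{t\mathcal L_k}W|^2dt=\frac1{2\pi}\int_\R|(i\xi-\mathcal L_k)^{-1}W|^2d\xi\le CN^{2j+2}|W|^2 .
\]
Along \eqref{lin}, $\frac d{dt}\mathcal G_k(W)=-|W|^2$. We take $\gamma=j+\frac32$ and $\mathcal I_k=N^{-2\gamma}\mathcal G_k$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}

Let $\gamma$ be given by Lemma \ref{lem:2d} or Lemma \ref{lem:3d}. In both theorems
\[
s>1+\frac d2,\qquad \beta:=\frac{m-s}{2\gamma}>1 .
\]

\subsection{The asymptotic behavior}

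\begin{lemma}\label{lem:decay}
There are $\delta,C>0$, independent of $T$, such that if $S:=\sup_{[0,T]}\|U\|_{H^m}\le\delta$, then
\begin{equation}\label{low}
\|U(t)\|_{H^s}\le CS(1+t)^{-\beta}\ \text{ on }[0,T],\qquad
\int_0^T\|\nabla\vt\|_{H^s}\,dt\le CS .
\end{equation}
\end{lemma}
\begin{proof}
{\bf Recovering the dissipation.} Write $\partial_t\hat U_k=\mathcal L_k\hat U_k+\hat{\mathcal N}_k$. Since $H^{s-1}$ is an algebra, \eqref{pert} gives
\[
\|\mathcal N\|_{H^{s-1}}\le C\|U\|_{H^s}\big(\|U\|_{H^s}+\|\nabla\vt\|_{H^s}\big).
\]
Let $\mathcal I=\sum_{k\ne0}(1+|k|^2)^s\mathcal I_k(\hat U_k)$. We use \eqref{comp} for $k\neq0$ and \eqref{zero} for the zero mode. This yields
\[
\frac{d}{dt}\mathcal I\le-c\|U\|_{H^{s-\gamma}}^2+C\|\nabla\vt\|_{H^s}^2+C\|U\|_{H^s}^2\big(\|U\|_{H^s}+\|\nabla\vt\|_{H^s}\big).
\]
For small fixed $\eta$, the functional $\mathcal F=\mathcal E_s+\eta\mathcal I$ is comparable to $\|U\|_{H^s}^2$. Moreover $\|\nabla U\|_{L^\infty}\le C\|U\|_{H^s}$ and $\|\Delta\vt\|_{L^\infty}\le C\|\nabla\vt\|_{H^s}$. Lemma \ref{lem:energy} and Young's inequality give
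\[
\mathcal F'+2c_1\big(\|\nabla\vt\|_{H^s}^2+\|U\|_{H^{s-\gamma}}^2\big)\le C\|U\|_{H^s}^3 .
\]

{\bf Absorbing the nonlinear terms.} By \eqref{interp}, the right side is at most $C\delta\|U\|_{H^{s-\gamma}}^2$. For small $\delta$ we obtain
\begin{equation}\label{lyap}
\mathcal F'+c_1\big(\|\nabla\vt\|_{H^s}^2+\|U\|_{H^{s-\gamma}}^2\big)\le0 .
\end{equation}

{\bf Splitting the frequencies.} By \eqref{split}, for every $K\ge1$,
\[
\mathcal F'+c_2K^{-1}\mathcal F\le CK^{-1-2\beta}S^2 .
\]
Choose $K=1+c_2t/(2\beta+1)$. Then $(K^{2\beta+1}\mathcal F)'\le CS^2$, which gives the first bound in \eqref{low}. By \eqref{lyap} and the Cauchy--Schwarz inequality, the integral of $\|\nabla\vt\|_{H^s}$ over $[2^j-1,2^{j+1}-1]\cap[0,T]$ is at most $CS\,2^{j(1/2-\beta)}$. Summing over $j\ge0$ gives the second bound.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}

\begin{proof}
Suppose that $\|U\|_{H^m}\le\delta$ on $[0,T]$. By Lemma \ref{lem:decay} and $\beta>1$, the coefficient in \eqref{energy} has time integral at most $C\delta$. Gronwall's inequality with $\alpha=m$ gives
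\[
\sup_{[0,T]}\|U\|_{H^m}\le C_*\|U_0\|_{H^m},
\]
where $C_*\ge1$ is independent of $T$. Take $\e_0=\delta/(2C_*)$. By continuity and Lemma \ref{lem:local}, the solution is global and this bound holds for all time. Interpolating it with \eqref{low} gives
\[
\|U(t)\|_{H^\alpha}\le C\|U_0\|_{H^m}(1+t)^{-\frac{m-\alpha}{2\gamma}},\qquad s\le\alpha\le m.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Plane waves and their decomposition}

Given $k\in\Z^2\setminus\{0\}$, put $n=k/|k|$ and $\ell=2\pi/|k|$. Write $b=b_1n+b_2n'$, where $n'$ is a unit vector orthogonal to $n$. We choose the signs of $k$ and $n'$ so that $b_1,b_2\ge0$. Since $(D_r)$ fails, one of two cases occurs.
\begin{itemize}
\item The field $b$ is parallel to some $k$. We fix this $k$, so that $b_2=0$, and we let $\e\to0$.
\item There is a sequence of $k$ with $0<|k|^{r+1}b_2\to0$. We then put $\e=b_2$.
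\end{itemize}
In both cases we have a sequence of pairs $(k,\e)$ and a fixed $c_0>0$ such that
\begin{equation}\label{choice}
0\le b_2\le\e,\qquad b_2+\e\ell\ge c_0\e,\qquad \e|k|^{r+1}\to0,\qquad b_1\to|b| .
\end{equation}

Our data will be $\ell$-periodic functions of $x\cdot n$. By uniqueness, so is the solution. Write $u=vn+wn'$ and $B=b_1n+hn'$. Note that $h$ is now the full transverse field. We pass to the Lagrangian mass coordinate $y$, in which the period is still $\ell$. From now on, time derivatives and means refer to this coordinate. Set
\[
\tau=\frac1\rho,\qquad p=\frac\theta\tau,\qquad \Pi=p+\frac{h^2}2,\qquad g=\frac{\theta_y}\tau,\qquad q=\theta_t .
\]
Then \eqref{mhd} and \eqref{means} become
\begin{gather}
\tau_t=v_y,\quad (\tau h)_t=b_1w_y,\quad v_t=-\Pi_y,\quad w_t=b_1h_y,\quad c_vq+pv_y=\kappa g_y,\label{lag}\\
\av\tau=1,\quad\av v=\av w=0,\quad\av{\tau h}=b_2,\quad
\av{c_v\theta+\tfrac12(v^2+w^2+\tau h^2)}=c_v+\tfrac12b_2^2 .\label{lagmeans}
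\end{gather}

For $V=(\tau,h,v,w)$, the first four equations read $V_t+AV_y=-ge_3$, where
\[
A=\begin{pmatrix}0&0&-1&0\\0&0&h/\tau&-b_1/\tau\\-\theta/\tau^2&h&0&0\\0&-b_1&0&0\end{pmatrix},\qquad e_3=\begin{pmatrix}0\\0\\1\\0\end{pmatrix}.
\]
The eigenvalues of $A$ solve
\begin{equation}\label{disp}
(\tau\lambda^2-b_1^2)(\lambda^2-\theta/\tau^2)=\lambda^2h^2 .
\end{equation}
Because $|b|\notin\{0,1\}$, they are uniformly separated for $(\tau,h,\theta)$ in a fixed small neighborhood $\mathcal O$ of $(1,0,1)$. There are two transverse speeds $\lambda_1=-\lambda_2$, with $\lambda_1$ near $b_1$, and two acoustic speeds $\lambda_3=-\lambda_4$, with $\lambda_3$ near $1$. The transverse eigenvectors are
\begin{equation}\label{R}
R_j=\Big(-\frac{h}{\lambda_j^2-\theta/\tau^2},\ 1,\ \frac{\lambda_jh}{\lambda_j^2-\theta/\tau^2},\ -\frac{b_1}{\lambda_j}\Big),\qquad j=1,2 .
\end{equation}
We normalize $R_3$ and $R_4$ to have $v$-component $1$, and let $L_1,\dots,L_4$ be the dual basis. At $h=0$ we have $e_3=\frac12(R_3+R_4)$. Differentiating \eqref{disp} along $R_1$ gives
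\begin{equation}\label{gnl}
R_1\cdot\nabla_V\lambda_1=h\,G(\tau,h,\theta),\qquad G(1,0,1)=\frac{3b_1}{2(b_1^2-1)},
\end{equation}
with $G$ smooth. Put $G_0=\frac{3|b|}{2(|b|^2-1)}\neq0$.

Write $V_y=\sum_jz_jR_j$ and $D_j=\partial_t+\lambda_j\partial_y$. Then
\begin{equation}\label{DV}
D_jV=\sum_l(\lambda_j-\lambda_l)z_lR_l-ge_3 .
\end{equation}
We differentiate the system in $y$ and use that $R_j$ does not depend on $v$. This gives $\partial_tz_i+\partial_y(\lambda_iz_i)=f_i$, where
\begin{equation}\label{f}
f_i=-\sum_{j\ne l}(\lambda_j-\lambda_l)\big(L_i(R_l\cdot\nabla_V)R_j\big)z_jz_l-\sum_j(L_i\partial_\theta R_j)z_jD_j\theta-(L_ie_3)g_y .
\end{equation}
The system is invariant under $(h,w)\mapsto(-h,-w)$. This symmetry changes the sign of $z_1,z_2$ and fixes $z_3,z_4$. We deduce the following rule.

\smallskip
\noindent{\bf Parity rule}: a coefficient in \eqref{f} is odd in $h$, and hence $O(|h|)$, whenever an odd number of its indices belong to $\{1,2\}$. In the same way, the $h$- and $w$-components of $R_3$ and $R_4$ are $O(|h|)$.

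\subsection{The initial data}

Fix a smooth $1$-periodic function $\varphi_0$ of mean zero that equals $2$ near $0$. Fix $\psi\in C_c^\infty(\R)$ with integral zero, $|\psi|\le1$, $|\psi'|\le1$ and $\psi'(0)=-\operatorname{sgn}G_0$. For large $M$, let $\varphi$ be the periodic extension of $\varphi_0(y)+\psi(My)$, $|y|\le\frac12$.

We will first choose $M$ large and then $\e\le1/M$ small. Constants written $C$ or $O(\cdot)$ may depend on $b,\kappa,c_v,c_0,\varphi_0,\psi$. \emph{They do not depend on $M$ or on the pair $(k,\e)$.} Define
\begin{gather*}
h_0=h_*+\e\ell\varphi(y/\ell),\qquad w_0=\av{h_0}-h_0,\qquad
\tau_0=1-\frac{h_0^2-\av{h_0^2}}{2(b_1^2-1)},\\
v_0=b_1(1-\tau_0),\qquad \theta_0=\theta_*+\kappa^{-1}\partial_y^{-1}v_0 .
\end{gather*}
Here $\partial_y^{-1}f$ is the primitive of $f-\av f$ with mean zero. For $|h_*|\le2\e$ we have $\av{\tau_0h_0}=h_*+O(\e^3)$. So there are constants $h_*=b_2+O(\e^3)$ and $\theta_*=1+O(\e^2)$ for which \eqref{lagmeans} holds. By construction and \eqref{choice},
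\begin{equation}\label{h0}
\av{|h_0'|}\le C\e,\quad |h_0'|\le M\e,\quad h_0'(0)=-M\e\operatorname{sgn}G_0,\quad h_0(0)\ge c_0\e-C\e^3 .
\end{equation}

Comparison with \eqref{R} shows that $\partial_yV_0=h_0'(R_1+O(\e^2))$. At $t=0$ we also have $\kappa g=v/\tau$ and $c_vq=(1-\theta)v_y/\tau+v(1/\tau)_y$. Therefore
\begin{equation}\label{init}
|z_1-h_0'|+|z_2|+|z_3|+|z_4|+|g|+|q|\le C\e^2\qquad\text{at }t=0 .
\end{equation}

In Eulerian coordinates, $|U_0|\le C\e$ and $|\nabla^jU_0|\le C_{j,M}\,\e\ell^{1-j}$ for $j\ge1$. By interpolation,
\begin{equation}\label{size}
\|U_0\|_{H^{r+2}}\le C_M\,\e|k|^{r+1}.
\end{equation}

\subsection{A priori estimates up to the breaking time}

Let $T_*$ be the lifespan in $H^4$. By Lemmas \ref{lem:local} and \ref{lem:energy}, the solution is smooth before $T_*$ as long as $|U|\le\frac14$. Define the characteristics of the first family and their Jacobian by
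\[
\partial_tY=\lambda_1(t,Y),\qquad Y(0,\xi)=\xi,\qquad \mu=\partial_\xi Y>0,\qquad Z(t,\xi)=\mu\,z_1(t,Y).
\]
Then
\begin{equation}\label{muZ}
\partial_t\mu=\mu\,\partial_y\lambda_1,\qquad \partial_tZ=\mu f_1 .
\end{equation}
Set
\[
T_1=\frac{16}{|G_0|c_0M\e^2},\qquad E=\e^2+\sup_{[0,T]}\|(z_3,z_4,g,q)\|_{L^\infty},
\]
where $T<T_*$ and $T\le T_1$. We assume that on $[0,T]$
\begin{equation}\label{boot}
(\tau,h,\theta)\in\mathcal O,\qquad |Z|\le2(\e+|h_0'|),\qquad |z_2|\le\e,\qquad E\le\e .
\end{equation}
By \eqref{init}, these hold with room to spare at $t=0$.

We call a smooth function $\Phi(\tau,h,v,\theta)$ \emph{even} if it is even in $h$. Examples are $\tau$, $v$, $\theta$, $p$, $\Pi$ and the $\lambda_j$. We write $\{\Phi,\Phi'\}=\Phi_t\Phi'_y-\Phi_y\Phi'_t$.

\begin{lemma}\label{lem:basic}
Under \eqref{boot} the following hold.

(i) $\av{|z_1|}\le C\e$. Moreover $\int|z_1|\,dt\le C\e$ along any characteristic of a family $j\ne1$, over any time interval of length at most $1$.

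(ii) $|h|+|w|\le C\e$ and $|\tau-1|+|v|+|\theta-1|\le CE$.

(iii) For even $\Phi$ and $\Phi'$,
\[
|\Phi_t|+|\Phi_y|\le C(\e|z_1|+E),\qquad \av{|\Phi_t|+|\Phi_y|}\le CE,\qquad \av{|\{\Phi,\Phi'\}|}\le CE^2 .
\]

(iv) $|f_1|+|f_2|\le CE(|z_1|+\e)$. For $i=3,4$,
\[
f_i=-\frac{z_3+z_4}{2\kappa}+O(\e|z_1|+\e^2+|q|).
\]
\end{lemma}
\begin{proof}
(i) The first bound follows from $|z_1|\,dy=|Z|\,d\xi$ and \eqref{h0}. Write a characteristic of the family $j$ as $Y(t,\xi(t))$. Then $\mu\dot\xi=\lambda_j-\lambda_1$, so $\xi(t)$ is monotone and
\[
\int|z_1|\,dt\le C\int(\e+|h_0'(\xi)|)\,|d\xi| .
\]
The speeds are bounded, $Y$ is increasing in $\xi$, and $Y(t,\xi+\ell)=Y(t,\xi)+\ell$. Hence $\xi$ moves by at most $C$ in unit time. Now use \eqref{h0}.

(ii) and (iii). By (i), $\av{|V_y|}\le C\e$. With \eqref{lagmeans} this gives $|h|+|v|+|w|\le C\e$. For even $\Phi$, \eqref{R} shows that $R_j\cdot\nabla_V\Phi=O(\e)$ for $j=1,2$. Thus
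\begin{equation}\label{even}
\Phi_y=(R_1\cdot\nabla_V\Phi)z_1+O(E),\qquad \Phi_t=-\lambda_1(R_1\cdot\nabla_V\Phi)z_1+O(E).
\end{equation}
The terms in $z_1^2$ cancel in $\{\Phi,\Phi'\}$, and (iii) follows. In particular, the oscillations of $\tau$, $v$ and $\theta$ are $O(E)$. Their means are controlled by \eqref{lagmeans}, which proves (ii).

(iv) We have $|D_j\theta|\le CE$ and
\[
\kappa g_y=c_vq+pv_y=c_vq+z_3+z_4+O(\e|z_1|+\e^2).
\]
Also $L_ie_3=\frac12+O(\e)$ for $i=3,4$. Insert these in \eqref{f}, apply the parity rule, and use $|z_2|\le\e$ and $\e^2\le E\le\e$.
\end{proof}

The next lemma is the main step. It shows that the acoustic and thermal variables stay of size $\e^2$, however steep the transverse wave becomes.

\begin{lemma}\label{lem:E}
Under \eqref{boot}, $E\le C\e^2$.
\end{lemma}
\begin{proof}
{\bf Step 1: weak norms.} From \eqref{lag},
\begin{gather*}
\tau_t-v_y=0,\qquad v_t+(\theta-\tau)_y=-\big((\tau-1)(1-p)+\tfrac12h^2\big)_y,\\
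c_v\theta_t+v_y-\kappa\theta_{yy}=(1-p)v_y+\kappa\big((1-\tau)g\big)_y .
\end{gather*}
By Lemma \ref{lem:basic} and the embedding $L^1\subset H^{-1}$, the right sides are $O(\e^2)$ in $H^{-1}$. All nonzero frequencies have modulus at least $|k|\ge1$. Remark \ref{rem:acoustic}, with $a=1-\tau$, and Duhamel's formula give
\[
\|(\tau-1,\,v,\,\theta-\av\theta)\|_{H^{-1}}\le C\e^2 .
\]
Since $g=\theta_y+(1-\tau)g$ and $c_vq=\kappa g_y-v_y+(1-p)v_y$, we conclude that
\begin{equation}\label{weak}
\|(v,g,q)\|_{H^{-3}}\le C\e^2 .
\end{equation}

{\bf Step 2: oscillations.} We claim that, for $\chi\in\{v,g,q\}$ and $|y-y'|\le1$,
\begin{equation}\label{osc}
|\chi(t,y)-\chi(t,y')|\le C\big(\e^2+E|y-y'|^\nu\big).
\end{equation}
By Lemma \ref{lem:basic}(i), this holds for every function whose $y$-derivative is $O(\e|z_1|+E)$. That covers $v$ and $g$. To treat $q$, define
\begin{equation}\label{Qdef}
\omega=pv\,v_y+\theta\,\Pi_y,\qquad \Psi=\partial_y^{-1}\omega,\qquad Q=\kappa(q-gv)+\Psi .
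\end{equation}
The functions $gv$ and $\Psi$ satisfy \eqref{osc} for the same reason. It therefore suffices to prove \eqref{osc} for $Q$.

Let $J=\kappa g_t-pv_t$. Differentiating $\tau g=\theta_y$ and the heat equation in time gives
\[
\tau g_t=q_y-gv_y,\qquad c_vq_t=J_y-\{p,v\}.
\]
Using $v_t=-\Pi_y$ and $\kappa g_y=c_vq+pv_y$, we find
\[
\tau J=\kappa q_y-\kappa gv_y+\theta\Pi_y=Q_y+c_vqv+\av\omega .
\]
Insert these identities in $Q_t=\kappa(q_t-g_tv-gv_t)+\Psi_t$. The two terms containing $vq_y$ cancel. With $\bar\kappa=\kappa/c_v$, we are left with
\begin{equation}\label{Qeq}
Q_t-\bar\kappa\Big(\frac{Q_y}\tau\Big)_y=\kappa q\Big(\frac v\tau\Big)_y+\bar\kappa\av\omega\Big(\frac1\tau\Big)_y-\bar\kappa\{p,v\}+\frac{\kappa gvv_y}\tau-\kappa gv_t+\Psi_t .
\end{equation}
Moreover
\[
\omega_t=(pv\,v_t+\theta\,\Pi_t)_y+\{pv,v\}+\{\theta,\Pi\},
\]
so $\av{|\Psi_t|}\le CE$ by Lemma \ref{lem:basic}(iii). The same lemma bounds the other terms on the right of \eqref{Qeq} by $CE^2$ in $L^1$. By \eqref{init}, and Lemma \ref{lem:basic} at $T=0$, we have $|Q(0)|\le C\e^2$. Lemma \ref{lem:nash} now gives \eqref{osc} for $Q$.

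Compare $\chi$ with its mollification at a scale $\eta\in(0,1)$. From \eqref{weak} and \eqref{osc} we get
\begin{equation}\label{vgq}
\|(v,g,q)\|_{L^\infty}\le C\eta^\nu E+C_\eta\e^2 .
\end{equation}

{\bf Step 3: the acoustic waves.} We have $D_3z_3=f_3-z_3\partial_y\lambda_3$. Lemma \ref{lem:basic} and \eqref{DV} give
\[
D_3z_3=-\frac{z_3+z_4}{2\kappa}+O(\e|z_1|+\e^2+|q|),\qquad D_3v=2z_4+O(\e|z_1|+\e^2+|g|).
\]
The first formula holds also for $D_4z_4$, while $D_4v=-2z_3+O(\e|z_1|+\e^2+|g|)$. Hence $\zeta_3=z_3+\frac v{4\kappa}$ and $\zeta_4=z_4-\frac v{4\kappa}$ satisfy
\[
D_i\zeta_i+\frac{\zeta_i}{2\kappa}=O\big(\e|z_1|+\e^2+|v|+|g|+|q|\big),\qquad i=3,4 .
\]
Integrate along the characteristics. On each unit time interval, the term $\e|z_1|$ contributes $O(\e^2)$ by Lemma \ref{lem:basic}(i). The exponential damping makes these contributions summable. Together with \eqref{init} and \eqref{vgq}, this gives $E\le C\eta^\nu E+C_\eta\e^2$. Fixing $\eta$ small completes the proof.
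\end{proof}

\begin{lemma}\label{lem:trans}
Under \eqref{boot}, we have $\mu\le C$ and
\[
|z_2|\le\frac{C\e}M,\qquad |Z-h_0'|\le\frac CM(\e+|h_0'|),\qquad |h(t,Y(t,\xi))-h_0(\xi)|\le\frac{C\e}M .
\]
\end{lemma}
\begin{proof}
We use $E\le C\e^2$ and $\e^2T_1=C/M$ throughout. By \eqref{gnl}, \eqref{muZ} and \eqref{even},
\begin{equation}\label{mu}
\partial_t\mu=GhZ+O(\e^2)\mu .
\end{equation}
Since $|GhZ|\le CM\e^2$, Gronwall's inequality gives $\mu\le C$. Then Lemma \ref{lem:basic}(iv) yields $|\partial_tZ|\le C\e^2(\e+|h_0'|)$. With \eqref{init}, this proves the bound on $Z$.

Next, $D_2z_2=f_2-z_2\partial_y\lambda_2=O\big(\e^2(|z_1|+\e)\big)$. By Lemma \ref{lem:basic}(i),
\[
|z_2|\le C\e^2+C\e^3(1+T_1)\le C\e/M .
\]

Finally, $\lambda_1=b_1+O(\e^2)$ by \eqref{disp}. From \eqref{R}, \eqref{DV} and the parity rule,
\[
D_1(h-w)=O(\e^3),\qquad (h+w)_y=O\big(\e^2|z_1|+|z_2|+\e^3\big).
\]
The first identity shows that $h-w$ changes by $O(\e/M)$ along $Y$. By \eqref{lagmeans}, $\av{h+w}=b_2+O(\e^3)$. So the second shows that $h+w=b_2+O(\e/M)$ everywhere. Adding the two statements gives the bound on $h$.
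\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}
Fix $M$ large, and then take $(k,\e)$ far along the sequence \eqref{choice}. Lemmas \ref{lem:basic}--\ref{lem:trans} strictly improve every condition in \eqref{boot}. By continuity, all these estimates hold for every $t<T_*$ with $t\le T_1$.

Follow the characteristic with label $\xi=0$. By \eqref{gnl}, \eqref{h0} and Lemma \ref{lem:trans}, along it
\[
h\ge\frac{c_0\e}2,\qquad Z\operatorname{sgn}G_0\le-\frac{M\e}2,\qquad G\operatorname{sgn}G_0\ge\frac{|G_0|}2 .
\]
Since $M$ is large, \eqref{mu} gives
\[
\partial_t\mu(t,0)\le-\frac{|G_0|c_0M\e^2}8+C\e^2\le-\frac1{T_1}.
\]
If $T_*>T_1$, then $\mu(T_1,0)\le0$. This is impossible for a smooth solution. Hence $T_*\le T_1<\infty$.

On $[0,T_*)$ we have $|U|\le C\e$. The Eulerian derivatives of the temperature are $\nabla\theta=gn$ and $\theta_t=q-vg$, and both are $O(\e^2)$. Suppose that $\nabla(\rho,u,B)$ were bounded on $[0,T_*)$. Then $\Delta\theta$ would be bounded by the heat equation, and $\|U\|_{H^4}$ by Lemma \ref{lem:energy}. This contradicts Lemma \ref{lem:local}.

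Since $M$ is fixed, \eqref{choice} and \eqref{size} show that $\e$ and $\|U_0\|_{H^{r+2}}$ can be taken as small as we wish. This proves the theorem.
\end{proof}

\end{document}
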